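\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[On cyclic algebras over function fields of surfaces]
{On cyclic algebras over function fields of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a field of transcendence degree at most two over
$\FF_p$ and let $\ell$ be a prime. We prove that the
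$\ell$-primary part of the Brauer group of $F$ is generated by
cyclic algebras whenever $F$ contains the $\ZZ_\ell$-extension of
$\FF_p$. The $\ell$th roots of unity need not lie in $F$. It
follows that over any field of transcendence degree at most two
over $\FF_p$, every Brauer class of $\ell$-power order is split by
a Galois $\ell$-extension, and every central simple algebra has a
nilpotent splitting field. The proof rests on a second moment
computation with curves over large finite fields.
\end{abstract}

\maketitle

\begin{section}{Introduction}

Let $F$ be a field. Among the central simple $F$-algebras, the
best understood are the \emph{cyclic algebras}, the crossed
products attached to cyclic extensions of $F$. Aljadeff, Cuadra,
Gelaki and Meir \cite{ACGM} showed that a tensor product of cyclic
algebras is always a quotient of a finite dimensional Hopf algebra
over $F$. They called the group of Brauer classes of such
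quotients the Hopf-Schur group, and they asked whether it is all
of $\Br(F)$ and whether its elements have abelian splitting
fields. Meir \cite{Me} answered the first question in the
affirmative. This leaves two classical problems on the Brauer
group itself (see \cite{ABGV}). Is $\Br(F)$ generated by cyclic
algebras? Is every class split by an abelian extension of $F$? A
positive answer to the first gives one to the second, and both can
be studied one prime $\ell$ at a time.

The answers are positive for global fields, for $\ell$ equal to
the characteristic \cite[\S 9.1]{GS}, and for fields containing
all $\ell$-power roots of unity \cite{MS}. In the absence of roots
of unity, the Merkurjev-Suslin theorem expresses a class of order
$\ell$ only as a corestriction from $F(\mu_\ell)$ of a sum of
cyclic algebras, and the difficulty is to descend to $F$.
Merkurjev \cite{M} did this when $[F(\mu_\ell):F]\leq 3$, and
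Matzri \cite{Ma} when $\ell=5$. Belmans and Van den Bergh
\cite{BV} have since shown that all division algebras of degree
$5$ are cyclic. For arbitrary $\ell$ there are results over fields
of a local nature, such as Saltman's theorem on $p$-adic curves
\cite{Sa}. The purpose of this article is to carry out the
descent, for every $\ell$, over function fields of surfaces in
positive characteristic.

\begin{theorem}\label{main1}
Let $F$ be a field of transcendence degree at most two over
$\FF_p$, and let $\ell$ be a prime. Suppose that $F$ contains the
$\ZZ_\ell$-extension of $\FF_p$. Then every class of $\ell$-power
order in $\Br(F)$ is represented by a tensor product of cyclic
algebras of $\ell$-power degree. In particular, it is split by an
abelian $\ell$-extension of $F$.
\end{theorem}

The $\ZZ_\ell$-extension of $\FF_p$ is the union of the fields
$\FF_{p^{\ell^j}}$. Adjoining it to a field does not change the
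degree of the $\ell$th cyclotomic extension. For instance, if $F$
is the rational function field in two variables over this union
and $\ell\neq p$, then $[F(\mu_\ell):F]$ is the order of $p$
modulo $\ell$, which can be arbitrarily large.

The proof has two steps, for which we fix the following notation.
Let $k=\overline{\FF}_p$, let $k_0$ be an \emph{infinite} subfield
of $k$, and put $\Gamma=\Gal(k/k_0)$. Let $X$ be a smooth
projective geometrically connected surface over $k_0$ with a very
ample divisor $H$, and put $Y=X\otimes_{k_0}k$, $F=k_0(X)$ and
$E=k(Y)$. Curves on $Y$ are integral unless we say otherwise. A
\emph{flag} is a pair $(C,P)$, where $C$ is a curve on $Y$ and $P$
is a closed point of its normalization $\widetilde C$. Let $V$ be
the complex vector space with the flags as a basis. For distinct
curves $C$ and $D$ put
$$[C,D]=\sum_{P\in\widetilde C}\ord_P(D)\,(C,P)
-\sum_{P\in\widetilde D}\ord_P(C)\,(D,P)\in V.$$ Put $[C,C]=0$,
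and extend the bracket bilinearly to divisors. The tame symbol of
$\{f,g\}\in K_2(E)$ along $C$ is the function $\pm
g^{v_C(f)}/f^{v_C(g)}$ on $C$. Taking the divisors of all the tame
symbols gives a homomorphism
$$\partial:K_2(E)\to V,\qquad \partial\{f,g\}=[\dv f,\dv g].$$
A \emph{weight} is a linear map $w:V\to\CC$ with the following two
properties:
\begin{enumerate}
\item $w[\dv f,\dv g]=0$ for all $f\in F^*$ and $g\in E^*$.
\item There is a nontrivial continuous character $\chi$ of $\Gamma$
such that $w(\sigma v)=\chi(\sigma)w(v)$ for all $\sigma\in\Gamma$
and $v\in V$.
\end{enumerate}
Weights are the obstructions to our descent. The first step, in
Section \ref{sec-count}, shows that on sufficiently ample curves
defined over $k_0$ a weight depends only on the point.

\begin{theorem}\label{main2}
Let $w$ be a weight, and let $P\in Y$ be a point of degree $e$
over $k_0$. Then $w(D,P)$ has the same value for all smooth curves
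$D$ through $P$ which are defined over $k_0$ and belong to $|nH|$
for some $n\geq 2e+3$.
\end{theorem}

In Section \ref{sec-move} we pass from these curves to arbitrary
ones, and obtain the second step.

\begin{theorem}\label{main3}
For every $\xi\in K_2(E)$ there is a positive integer $N$ such
that
$$N\xi=\sum_i\{f_i,g_i\}+\eta,$$
where $f_i\in F^*$, $g_i\in E^*$, and $\eta$ has trivial tame
symbol along every curve on $Y$.
\end{theorem}

The point is that the first slots lie in the small field $F$, so
the projection formula applies to these symbols. In Section
\ref{sec-main} we combine this with the Merkurjev-Suslin theorem
to prove Theorem \ref{main1}. There we also deduce the following
statement, which has no hypothesis on the constants.

\begin{corollary}\label{cor}
Let $F$ be any field of transcendence degree at most two over
$\FF_p$.
\begin{enumerate}
\item Every class of $\ell$-power order in $\Br(F)$ is split by a
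Galois extension whose group is a metabelian $\ell$-group.
\item Every central simple $F$-algebra is split by a Galois
extension with nilpotent group.
\item If $F$ has no cyclic extension of degree $\ell$, then
$\Br(F)$ has no element of order $\ell$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{main1} answers the question of \cite{ACGM} on abelian
splitting fields for the classes it covers. It also shows that
these classes are all reached by the explicit Hopf algebras
constructed there. It falls short of the two classical problems in
general. We say nothing about characteristic zero or about higher
transcendence degree, and for a field such as $\FF_p(x,y)$ we
obtain only Corollary \ref{cor}. The reason for the hypothesis on
the constants is that we have no control over the integer $N$. For
the same reason, the degrees of our cyclic algebras may exceed the
order of the class.
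\end{remark}

\begin{remark}
The shape of Theorem \ref{main3} goes back to Bass and Tate
\cite{BT} and to Merkurjev \cite{M}: for an extension of degree at
most three, $K_2$ is generated by symbols with one slot in the
base field. Splitting by radicals taken from a subfield is also
the theme of Bogomolov's conjecture, for which see \cite{CGR}. Our
use of positivity to prove a vanishing theorem is in the spirit of
Garland \cite{Ga}, and the correlation estimates resemble those in
Tao's algebraic regularity lemma \cite{T}. Completely split
divisors serve as relations in index calculus \cite{Di}. The use
of torsion in Picard groups to prescribe intersections over
$\overline{\FF}_p$ goes back to Artin \cite{Ar}.
\end{remark}

\end{section}

\begin{section}{The proof of Theorem \ref{main2}}\label{sec-count}

Let $w$ be a weight. If $A$ and $D$ are $\Gamma$-invariant
divisors, then $[A,D]$ is $\Gamma$-invariant, and so $w[A,D]=0$
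because $\chi\neq1$. Now let $C\in|aH|$, and let $D\in|nH|$ be
defined over $k_0$. Write $C=aH+\dv g$ and $D=nH+\dv f$ with $g\in
E^*$ and $f\in F^*$. Then $w[C,\dv f]=a\,w[H,\dv f]+w[\dv g,\dv
f]=0$. Hence
\begin{equation}\label{relation}
w[C,D]=\lambda(C)\,(C\cdot D),\qquad\text{where }\
\lambda(C):=\frac{w[C,H]}{(C\cdot H)}.
\end{equation}
We shall regard (\ref{relation}) as a system of linear equations
for the values of $w$, and cut it down to a finite system by
working over a finite field.

A smooth member of $|nH|$ is connected, so it is a curve. Since
$H$ is very ample, every subscheme of length at most $n+1$ imposes
independent conditions on $|nH|$. We use these facts without
further mention. The next lemma is a standard monodromy argument
(compare \cite{Ha}), arranged to work in every characteristic.

\begin{lemma}\label{monodromy}
Let $B_1,\ldots,B_t$ be distinct smooth curves on $Y$, with union
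$B$. Let $\Sigma$ be a finite set of points of $Y$, let
$n\geq|\Sigma|+3$, and let $\Lambda\subset|nH|$ be the system of
members through $\Sigma$. Let $\Lambda^\circ\subset\Lambda$ be the
open set of members which are smooth, meet every $B_i$
transversally, and contain no singular point of $B$ outside
$\Sigma$. Then $\Lambda^\circ$ is not empty. The finite \'etale
cover of $\Lambda^\circ$ whose points over $D$ are the $t$-tuples
of orderings of the sets $(D\cap B_i)\setminus\Sigma$ is
irreducible.
\end{lemma}

\begin{proof}
Let $B^\circ$ be the smooth locus of $B$ with $\Sigma$ removed. On
$\Lambda$, being singular at a given point is three conditions if
the point lies outside $\Sigma$, and two otherwise. Tangency to
$B$ at a given point of $B^\circ$ is two conditions. Tangency to
$B_i$ at a point of $\Sigma$ is one condition, and so is passing
through a given point outside $\Sigma$. Hence $\Lambda^\circ$ is
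not empty.

We must show that the monodromy group is the full product of
symmetric groups. The variety of triples $(D,x,y)$, with $x\neq y$
in $B_i\cap B^\circ$ and $x,y\in D$, is a projective bundle over
an irreducible base. So the group is doubly transitive on each set
$(D\cap B_i)\setminus\Sigma$. It therefore suffices to find, for
each $i$, an element which is a transposition on the $i$th set and
the identity on the others.

Fix $x\in B_i\cap B^\circ$, and let $D_0$ be a general member of
$\Lambda$ tangent to $B_i$ at $x$. Since subschemes of length
$|\Sigma|+4$ impose independent conditions, the same dimension
count shows that $D_0$ has contact exactly two with $B_i$ at $x$,
meets the $B_j$ transversally everywhere else, and avoids the
singular points of $B$ outside $\Sigma$. The incidence variety
$I=\{(D,y)\in\Lambda\times B^\circ: y\in D\}$ is smooth, and it is
finite and flat over a neighbourhood of $D_0$. Over the strict
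henselization of $\Lambda$ at $D_0$ it is a disjoint union of
sections and of one local piece of degree two. That piece is
regular, hence integral, and it is generically \'etale. The local
Galois group thus provides the required transposition.
\end{proof}

We now fix $P$, of degree $e$ over $k_0$, and an integer
$n\geq2e+3$. Write $k_0(P)=k_0(\theta)$, and fix a model of
$(X,H)$ over a finite subfield of $k_0$. Let $\kappa\subset k_0$
be a finite field which contains that subfield and the
coefficients of the minimal polynomial of $\theta$. Put
$\kappa'=\kappa(\theta)$ and $\Delta=\Gal(\kappa'/\kappa)$, which
we identify with $\Gal(k_0(P)/k_0)$. Set
\begin{gather*}
q=|\kappa|,\qquad Q=|\kappa'|=q^e,\qquad \eps=q^{-1/2},\qquad
m=\dim|nH|,\qquad M=q^m,\\
r=\dim|5H|,\qquad \delta=5n(H\cdot H),\qquad
\rho_s=\frac1{(\delta-s)!}\quad(s=1,2).
\end{gather*}
Since $k_0$ is infinite, $q$ can be taken arbitrarily large.
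Implied constants below depend only on the model, on $n$ and on
$e$.

An \emph{upper curve} is a smooth member of $|5H|$ defined over
$\kappa'$. A \emph{lower curve} is a smooth member of $|nH|$
defined over $\kappa$. A set $\Sigma\subset X(\kappa')$ is
\emph{separated} if the points $\sigma x$, for $\sigma\in\Delta$
and $x\in\Sigma$, are pairwise distinct. An \emph{upper flag} is a
pair $(C,x)$, where $C$ is an upper curve and $x\in C(\kappa')$
lies on no $\sigma C$ with $1\neq\sigma\in\Delta$. The points of
the upper flags on a given curve form a separated set. A
\emph{lower flag} is a pair $(D,x)$, where $D$ is a lower curve,
$x\in D(\kappa')$, and $\{x\}$ is separated. Finally, a pair
$(C,D)$ of an upper and a lower curve is \emph{split} if $C\cap D$
consists of $\delta$ distinct $\kappa'$-points, none of which lies
on a curve $\sigma C$ with $\sigma\neq1$. In that case $(C,x)$ is
an upper flag and $(D,x)$ is a lower flag for every $x\in C\cap
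D$, and (\ref{relation}) reads
\begin{equation}\label{split}
\sum_{x\in C\cap D}\big(w(C,x)-\lambda(C)\big)=\sum_{x\in C\cap
D}w(D,x).
\end{equation}

\begin{lemma}\label{count}
Let $\Sigma$ be a separated set of $s$ points, where
$s\in\{1,2\}$.
\begin{enumerate}
\item[(a)] Suppose that $(C,x)$ is an upper flag for all
$x\in\Sigma$. The number of lower curves $D\supset\Sigma$ with
$(C,D)$ split is $(\rho_s+O(\eps))MQ^{-s}$. If $C'$ has the same
property and is not conjugate to $C$, then the number with both
$(C,D)$ and $(C',D)$ split is $(\rho_s^2+O(\eps))MQ^{-s}$.
\item[(b)] Let $D\supset\Sigma$ be a lower curve. The number of upper
curves $C\supset\Sigma$ with $(C,D)$ split is
$(\rho_s+O(\eps))Q^{r-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Lang-Weil estimates \cite{LW}. A variety of dimension
$u$ over $\FF_q$ has $O(q^u)$ rational points, and it has
$q^u+O(q^{u-1/2})$ if it is geometrically irreducible. The
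constants depend only on the number of variables and on the number
and degrees of the defining equations and inequations. These data
are bounded for all the varieties below.

(a) Apply Lemma \ref{monodromy} to the $e$ conjugates of $C$ and
to the set $\Delta\Sigma$, which has at most $2e$ points. Note
that $C\cap\Delta\Sigma=\Sigma$. The system $\Lambda$ is a
projective space over $\kappa$ of dimension $m-es$, and only
$O(q^{m-es-1})$ of its $\kappa$-points lie outside
$\Lambda^\circ$. For $D\in\Lambda^\circ(\kappa)$, the pair $(C,D)$
is split exactly when the $\delta-s$ points of $(C\cap
D)\setminus\Sigma$ are $\kappa'$-rational. Consider the cover of
$\Lambda^\circ\otimes\kappa'$ given by the orderings of these
points, and take its Weil restriction along
$\Lambda^\circ\otimes\kappa'\to\Lambda^\circ$. Over $k$ this is
the cover of Lemma \ref{monodromy}, so it has
$(1+O(\eps))q^{m-es}$ points over $\kappa$. Exactly $(\delta-s)!$
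of them lie over each $D$ with $(C,D)$ split, and none lies over
any other $D$. This proves the first assertion. The second follows
in the same way from the $2e$ conjugates of $C$ and $C'$.

(b) Apply Lemma \ref{monodromy} to $D$, $\Sigma$ and $|5H|$, and
count over $\kappa'$. We find $(\rho_s+O(\eps))Q^{r-s}$ upper
curves $C\supset\Sigma$ which meet $D$ in $\delta$ distinct
$\kappa'$-points. Such a pair fails to be split only if $C$
contains both $x$ and $\sigma x$, for some $x\in D(\kappa')$ and
some $\sigma\neq1$. There are $O(Q^{1/2})$ points with $x=\sigma
x$, none of them in $\Sigma$, and each lies on $O(Q^{r-s-1})$ of
the curves $C$. There are $O(1)$ pairs $x\neq\sigma x$ with one
member in $\Sigma$, each lying on $O(Q^{r-s-1})$ curves. The
remaining $O(Q)$ pairs lie on $O(Q^{r-s-2})$ curves each. So at
most $O(Q^{r-s-1/2})$ curves are lost.
\end{proof}

The heart of the argument is that the equations (\ref{split}) have
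only the obvious solutions.

\begin{proposition}\label{gap}
Suppose that $q$ is large enough. Let $a$ and $b$ be real
functions on the upper and the lower flags, respectively, such
that
\begin{enumerate}
\item[(i)] $\sum_C a(C,x)=0$ for every point $x$, and
\item[(ii)] $\sum_{x\in C\cap D}a(C,x)=\sum_{x\in C\cap D}b(D,x)$ for
every split pair $(C,D)$.
\end{enumerate}
Then $a=0$ and $b=0$.
\end{proposition}

\begin{proof}
Extend $a$ and $b$ by zero to all other pairs. Let $U(C,D)$ and
$U'(C,D)$ be the two sides of (ii), and put
$$\|a\|^2=MQ^{-1}\sum a(C,x)^2,\qquad
\|b\|^2=Q^{r-1}\sum b(D,x)^2.$$ We claim that, summing over the
split pairs,
\begin{gather}
\sum U^2\geq(\rho_1-O(\eps))\|a\|^2,\qquad
\sum U'^2\geq(\rho_1-O(\eps))\|b\|^2,\label{squares}\\
\Big|\sum UU'\Big|=O(\eps^{1/2})\,\|a\|\,\|b\|.\label{cross}
\end{gather}
Since $\sum(U-U')^2=0$, the proposition follows from these
estimates. In proving them we use that each upper or lower curve
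has $O(Q)$ points over $\kappa'$.

{\bf 1.} The estimates (\ref{squares}). Expanding the square and
using Lemma \ref{count}(a) gives
$$\sum U^2=(\rho_1+O(\eps))\|a\|^2+
MQ^{-2}\sum_C\sum_{x\neq y}(\rho_2+O(\eps))\,a(C,x)a(C,y).$$ For
each $C$ we have $\sum_{x\neq y}a(C,x)a(C,y)\geq-\sum_xa(C,x)^2$.
The error terms for $C$ add up to at most
$O(\eps)(\sum_x|a(C,x)|)^2=O(\eps Q)\sum_xa(C,x)^2$. This proves
the first inequality. The second follows in the same way from
Lemma \ref{count}(b), with one difference: two distinct conjugate
points of $D$ never occur together in a split pair. Omitting such
pairs of points changes the main term by $O(Q^{r-2})\sum
b^2=O(Q^{-1})\|b\|^2$, which is harmless.

{\bf 2.} The decomposition of $\sum UU'$. Let $(x,y)$ run over the
ordered pairs, with $x=y$ allowed, for which $\Sigma=\{x,y\}$ is
separated, and put $s=|\Sigma|$. Let $\mathcal C_\Sigma$ be the
set of curves $C$ such that $(C,x)$ and $(C,y)$ are upper flags.
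Let $\mathcal D_\Sigma$ be the set of all members of $|nH|$ over
$\kappa$ which contain $\Sigma$. Then $|\mathcal
C_\Sigma|=O(Q^{r-s})$ and $|\mathcal
D_\Sigma|=(1+O(\eps))MQ^{-s}$. If $\mathbf 1$ is the indicator
function of the split pairs, then
$$\sum UU'=\sum_{(x,y)}\ \sum_{C\in\mathcal C_\Sigma}\
\sum_{D\in\mathcal D_\Sigma}\mathbf 1(C,D)\,a(C,x)\,b(D,y).$$ We
write $\mathbf 1=(\mathbf 1-\rho_s)+\rho_s$ and treat the two
parts in turn.

{\bf 3.} The part $\mathbf 1-\rho_s$. Fix $(x,y)$, and for
$C,C'\in\mathcal C_\Sigma$ put
$$K(C,C')=\sum_{D\in\mathcal D_\Sigma}
\big(\mathbf 1(C,D)-\rho_s\big)\big(\mathbf 1(C',D)-\rho_s\big).$$
By Lemma \ref{count}(a), $K(C,C')=O(\eps MQ^{-s})$ unless $C'$ is
one of the $e$ conjugates of $C$, in which case it is
$O(MQ^{-s})$. Hence $\sum_{C'}|K(C,C')|=O(\eps MQ^{r-2s})$. By the
Cauchy-Schwarz inequality in $D$, the contribution of $(x,y)$ is
at most
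$$O\big((\eps MQ^{r-2s})^{1/2}\big)
\Big(\sum_{C\in\mathcal C_\Sigma}a(C,x)^2\Big)^{1/2}
\Big(\sum_{D\in\mathcal D_\Sigma}b(D,y)^2\Big)^{1/2}.$$ As $(x,y)$
runs over the pairs with a given $s$, each flag occurs
$O(Q^{s-1})$ times in these sums. A second application of
Cauchy-Schwarz bounds the total by
$$O\big((\eps MQ^{r-2})^{1/2}\big)
\Big(\sum a^2\Big)^{1/2}\Big(\sum
b^2\Big)^{1/2}=O(\eps^{1/2})\|a\|\|b\|.$$

{\bf 4.} The part $\rho_s$. This part is
$\sum_{(x,y)}\rho_s\,A(x,y)B(x,y)$, where
$$A(x,y)=\sum_{C\in\mathcal C_\Sigma}a(C,x),\qquad
B(x,y)=\sum_{D\in\mathcal D_\Sigma}b(D,y).$$ The terms with $x=y$
vanish by (i), so let $x\neq y$. By Cauchy-Schwarz,
\begin{equation}\label{B}
\sum_{x\neq y}B(x,y)^2=O(MQ^{-1})\sum b^2.
\end{equation}
Let $A_0(x,y)$ be the sum of $a(C,x)$ over \emph{all} members $C$
of $|5H|$ over $\kappa'$ through $x$ and $y$. For fixed $x$, the
members through $x$ form a projective space of dimension $r-1$.
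Those which also pass through $y$ form a hyperplane in it, and
distinct points $y$ give distinct hyperplanes. The number of
hyperplanes through one point exceeds the number through two
points by $Q^{r-2}$. Therefore, by (i),
$$\sum_yA_0(x,y)^2\leq\sum_{\text{hyperplanes }\Pi}
\Big(\sum_{C\in\Pi}a(C,x)\Big)^2=Q^{r-2}\sum_Ca(C,x)^2.$$ The
difference $A_0(x,y)-A(x,y)$ is a sum over $O(Q^{r-2})$ curves
$C$, for each of which $(C,x)$ is an upper flag and $y\in
C\cap\sigma C$ for some $\sigma\neq1$. A given upper flag $(C,x)$
allows only $O(1)$ such points $y$. So Cauchy-Schwarz gives
$\sum(A_0-A)^2=O(Q^{r-2})\sum a^2$, and hence
\begin{equation}\label{A}
\sum_{x\neq y}A(x,y)^2=O(Q^{r-2})\sum a^2.
\end{equation}
By (\ref{B}) and (\ref{A}), this part is $O(Q^{-1/2})\|a\|\|b\|$.
This proves (\ref{cross}).
\end{proof}

We can now prove Theorem \ref{main2}. For a point $x$ which
carries an upper flag, let $c_\kappa(x)$ be the average of
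$w(C,x)-\lambda(C)$ over the upper flags at $x$. When $q$ is
large, Lemma \ref{count}(b) shows that every point with a lower
flag has an upper one. Put
$$a(C,x)=w(C,x)-\lambda(C)-c_\kappa(x),\qquad
b(D,x)=w(D,x)-c_\kappa(x).$$ By (\ref{split}), Proposition
\ref{gap} applies to the real parts of these functions and to
their imaginary parts. So $w(D,x)=c_\kappa(x)$ for every lower
flag. The upper flags, and hence the function $c_\kappa$, do not
depend on $n$.

Let $D\in|nH|$ and $D'\in|n'H|$ be two curves as in the theorem.
Choose $\kappa$ large enough for both $n$ and $n'$, and such that
$D$ and $D'$ are defined over $\kappa$ and $P\in X(\kappa')$. Then
$w(D,P)=c_\kappa(P)=w(D',P)$. \qed

\end{section}

\begin{section}{The proof of Theorem \ref{main3}}\label{sec-move}

We first construct smooth curves which meet a given curve only at
prescribed points.

\begin{lemma}\label{prescribe}
Let $k'$ be a finite extension of $k_0$, and put
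$\Gamma'=\Gal(k/k')$. Let $W$ be a $\Gamma'$-stable reduced curve
on $Y$, possibly reducible. Let $S$ be a finite $\Gamma'$-stable
set of smooth points of $W$, such that each $\Gamma'$-orbit of
components of $W$ carries exactly one $\Gamma'$-orbit of points of
$S$. Then for all sufficiently large and divisible $n$ there is a
smooth curve $A\in|nH|$, defined over $k'$, with $A\cap W=S$. The
intersection multiplicity at a point of $S$ on the component $C$
is $n(H\cdot C)/|S\cap C|$.
\end{lemma}

\begin{proof}
For $n$ divisible enough, these multiplicities define a
$\Gamma'$-invariant Cartier divisor $Z_n$ on $W$. The line bundle
$\mathcal O_W(Z_n)\otimes\mathcal O_W(-nH)$ has degree zero on
every component. It is thus a point of an algebraic group of
finite type over $\overline{\FF}_p$ \cite[\S9.2]{BLR}, and has
finite order. So for $n$ sufficiently divisible it is trivial over
$k$, and hence over $k'$ by Hilbert's Theorem 90. For $n$ large,
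Serre's vanishing theorem then gives a section $s$ of $\mathcal
O_Y(nH)$, defined over $k'$, whose restriction to $W$ has divisor
$Z_n$.

We may assume that $nH-W$ is very ample. Let $s_W$ be an equation
for $W$, and consider the sections $s+ts_W$ with $t\in
H^0(Y,\mathcal O_Y(nH-W))$. Being singular at a given point off
$W$ is three conditions on $t$. At a point of $S$ the section
$s_W$ is a local coordinate, so the differential of $s+ts_W$ is
nonzero there for general $t$. Thus a general $t$ gives a smooth
curve. Since $k'$ is infinite, we can choose such a $t$ over $k'$.
\end{proof}

Let $w$ be a weight with character $\chi$. By Lemma
\ref{monodromy}, and since $k_0$ is infinite, every point $P\in Y$
lies on curves $D$ as in Theorem \ref{main2}. We write $c(P)$ for
the common value of $w(D,P)$. Clearly $c(\sigma
P)=\chi(\sigma)c(P)$.

\begin{proposition}\label{constant}
Let $B$ be a smooth curve on $Y$ whose distinct conjugates under
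$\Gamma$ are disjoint. Then the function $u(P)=w(B,P)-c(P)$ is
constant on $B$.
\end{proposition}

\begin{proof}
Let $\Gamma_1$ be the kernel of $\chi$ and $k_1$ its fixed field.
Both $w$ and $c$ are $\Gamma_1$-invariant. Call a point
\emph{free} if its stabilizer in $\Gamma$ is contained in
$\Gamma_1$. Every curve has infinitely many free points. Indeed,
choose a function in $F$ which restricts to a nonconstant function
on the curve, and take the points where its value generates $k_1$
over $k_0$.

Let $P$ and $P'$ be free points of $B$. We show that $u(P)=u(P')$.
Choose $f\in F^*$ which is a local equation, at both $P$ and $P'$,
for the union of the conjugates of $B$. Let $W$ be the support of
$\dv f$. It is $\Gamma$-stable, and $P$ and $P'$ are smooth points
of it. On each $\Gamma_1$-orbit of components of $W$, other than
the orbit of $B$, choose a free point which is smooth on $W$. Do
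this so that the chosen points are not $\Gamma$-conjugate to each
other, nor to $P$ or $P'$. Let $S$ be the union of their
$\Gamma_1$-orbits with $\Gamma_1P$, and let $S'$ be the union with
$\Gamma_1P'$. Then
\begin{equation}\label{disjoint}
x\in S,\quad\sigma x\in S\quad\Longrightarrow\quad
\sigma\in\Gamma_1,
\end{equation}
and likewise for $S'$. By Lemma \ref{prescribe} there are smooth
curves $A$ and $A'$ in one system $|nH|$, defined over $k_1$, with
$A\cap W=S$ and $A'\cap W=S'$.

{\bf 1.} We claim that $w(A,x)=c(x)+\lambda(A)$ for every $x\in
S$. Since $W$ is $\Gamma$-stable, (\ref{disjoint}) shows that
$\sigma x\in A$ only for $\sigma\in\Gamma_1$. So $x$ is a smooth
point of the union of the conjugates of $A$. Apply Lemma
\ref{prescribe} over $k_0$ to this union and to the orbit $\Gamma
x$. We obtain a smooth curve $D$ over $k_0$, in an arbitrarily
high multiple of $H$, with $A\cap D=\Gamma_1x$. By Theorem
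\ref{main2} and $\Gamma_1$-invariance,
$$w[A,D]=(A\cdot D)\big(w(A,x)-c(x)\big).$$
Comparison with (\ref{relation}) proves the claim.

{\bf 2.} Let $C$ run over the components of $W$. By the claim,
$$w[\dv f,A]=\sum_Cv_C(f)\sum_{x\in S\cap C}
\frac{n(H\cdot C)}{|S\cap C|}\big(w(C,x)-c(x)\big)
-\lambda(A)\,(\dv f\cdot A),$$ and the last term is zero. The same
formula holds for $A'$ and $S'$. As $A-A'$ is principal, we have
$w[\dv f,A]=w[\dv f,A']$. The two double sums differ only in the
components belonging to $\Gamma_1B$. These contribute
$|\Gamma_1B|\,n(H\cdot B)\,u(P)$ to the first sum and
$|\Gamma_1B|\,n(H\cdot B)\,u(P')$ to the second. Hence
$u(P)=u(P')$.

{\bf 3.} So $u$ takes a single value $u_0$ on the free points of
$B$. Suppose that $P\in B$ is not free, and choose
$\sigma\notin\Gamma_1$ fixing $P$. Then $\sigma B=B$, because
distinct conjugates of $B$ are disjoint. It follows that $u(\sigma
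y)=\chi(\sigma)u(y)$ for all $y\in B$. Taking $y=P$ gives
$u(P)=0$, and taking $y$ free gives $u_0=0$. So $u$ is constant in
this case too.
\end{proof}

We turn to the proof of Theorem \ref{main3}. Write $\xi$ as a sum
of symbols $\{y_j,z_j\}$. We may replace $X$ by a blow-up at
closed points, since an element with trivial tame symbols on the
blow-up has trivial tame symbols on $Y$. Let $B$ be a
$\Gamma$-stable reduced divisor containing the supports of all the
$\dv y_j$ and $\dv z_j$. Blow up until the total transform of $B$
has normal crossings, and then blow up all its singular points
once more. After this last step the old components are smooth and
pairwise disjoint, and so are the new ones. We may therefore
assume that each component $B_i$ of $B$ satisfies the hypothesis
of Proposition \ref{constant}.

Let $w$ be a weight, and let $u_i$ be the constant value of
$w(B_i,P)-c(P)$. Then $w[B_i,B_j]=(B_i\cdot B_j)(u_i-u_j)$ for all
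$i$ and $j$. If the divisors of $y,z\in E^*$ are supported on $B$,
it follows that
$$w(\partial\{y,z\})=\sum_iu_i\,v_{B_i}(y)\,(B_i\cdot\dv z)
-\sum_ju_j\,v_{B_j}(z)\,(\dv y\cdot B_j)=0.$$ Thus every weight
vanishes on $\partial\xi$.

Let $V_0\subset V$ be the span of the vectors $\partial\{f,g\}$
with $f\in F^*$ and $g\in E^*$. It is $\Gamma$-stable. We show
that $\partial\xi\in V_0$. Let $w$ be any linear form on $V$ which
vanishes on $V_0$. Choose an open subgroup $\Gamma_0\subset\Gamma$
such that $\xi$ comes from $K_2(E^{\Gamma_0})$. The group $\Gamma$
is abelian, and the stabilizer of each flag is open. For a
character $\chi$ of $\Gamma/\Gamma_0$ we may therefore put
$$w_\chi(v)=\int_\Gamma\chi(\sigma)^{-1}w(\sigma v)\,d\sigma,$$
where the Haar measure has total mass one. Then
$w(\partial\xi)=\sum_\chi w_\chi(\partial\xi)$. For $\chi\neq1$
the form $w_\chi$ is a weight, so $w_\chi(\partial\xi)=0$. For
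$\chi=1$, note that $\sum_{\sigma\in\Gamma/\Gamma_0}\sigma\xi$ is
the image of a norm in $K_2(F)$. It is thus a sum of symbols with
entries in $F$, and again $w_\chi(\partial\xi)=0$. Hence
$w(\partial\xi)=0$, and so $\partial\xi\in V_0$.

The vector $\partial\xi$ and the generators of $V_0$ have integer
coordinates. So there are a positive integer $N_0$ and elements
$f_i\in F^*$, $g_i\in E^*$ such that
$\eta_0=N_0\xi-\sum_i\{f_i,g_i\}$ satisfies $\partial\eta_0=0$.
The tame symbols of $\eta_0$ are functions without zeros or poles
on complete curves. They lie in $k^*$, which is a torsion group,
and all but finitely many of them are equal to $1$. A further
positive multiple of $\eta_0$ therefore has trivial tame symbols.
\qed

\end{section}

\begin{section}{The proof of Theorem \ref{main1}}\label{sec-main}

For $\ell=p$ the conclusion holds over every field of
characteristic $p$, by the theorems of Teichm\"uller and Albert
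\cite[\S9.1]{GS}. Assume from now on that $\ell\neq p$. Fix a
compatible system of primitive $\ell^r$th roots of unity in $k$.
With $E$ as before, the Galois symbols give homomorphisms
$$h_r:K_2(E)\to H^2(E,\mu_{\ell^r}^{\otimes2})\cong\Br(E)[\ell^r],
\qquad \ell\,h_{r+1}=h_r.$$ The Merkurjev-Suslin theorem \cite{MS}
says in particular that each $h_r$ is surjective.

The next lemma is known from the work of Colliot-Th\'el\`ene and
Raskind \cite{CR}. We include the short proof available over
$\overline{\FF}_p$.

\begin{lemma}\label{unramified}
If $\eta\in K_2(E)$ has trivial tame symbol along every curve on
$Y$, then $h_r(\eta)=0$ for all $r$.
\end{lemma}

\begin{proof}
The residues of a Galois symbol are the classes of the tame
symbols \cite[\S7.5]{GS}. By purity for the Brauer group of a
smooth surface \cite{Gr}, the Galois symbols of $\eta$ lie in
$\Br(Y)[\ell^r]\otimes\mu_{\ell^r}$. Together they form an element
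$\tau$ of $T_\ell\Br(Y)\otimes\ZZ_\ell(1)$. Both $Y$ and $\eta$
are defined over some finite field, and the Frobenius of that
field fixes $\tau$. On the other hand,
$T_\ell\Br(Y)\otimes\ZZ_\ell(1)$ is torsion free, and the Kummer
sequence shows that it is a quotient of $H^2(Y,\ZZ_\ell(2))$. By
Deligne's theorem \cite{De}, no eigenvalue of Frobenius on
$H^2(Y,\mathbb Q_\ell(2))$ has absolute value $1$. Hence $\tau=0$.
\end{proof}

Let $F$ be as in Theorem \ref{main1}, and let $\alpha\in\Br(F)$
have order $\ell^r$. The class $\alpha$ comes from a subfield
which is finitely generated over the $\ZZ_\ell$-extension of
$\FF_p$, so we may assume that $F$ is such a field. Let $k_0$ be
the algebraic closure of $\FF_p$ in $F$, and put $E=Fk$. The field
$k_0$ is infinite. Every finite extension of $k_0$ has degree
prime to $\ell$, and so does every finite extension of $F$ inside
$E$.

If $F$ has transcendence degree at most one, then $\Br(E)=0$ by
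Tsen's theorem, and hence $\alpha=0$. Otherwise, since $k_0$ is
perfect, resolution of singularities for surfaces \cite{Li} gives
a smooth projective geometrically connected surface $X$ over $k_0$
with $F=k_0(X)$. Choose $\xi\in K_2(E)$ with $h_r(\xi)=\alpha_E$,
and write $N\xi=\sum_i\{f_i,g_i\}+\eta$ as in Theorem \ref{main3}.
Let $N=\ell^jN'$ with $N'$ prime to $\ell$. By Lemma
\ref{unramified},
$$N'\alpha_E=h_{r+j}(N\xi)=\sum_i\psi_i\cup(f_i).$$
Here $\psi_i\in H^1(E,\ZZ/\ell^{r+j})$ is, up to sign, the Kummer
character of $g_i$, and $(f_i)$ is the class of $f_i$ in
$H^1(F,\mu_{\ell^{r+j}})$.

The characters $\psi_i$ are defined, and this equality holds, over
some finite extension $F'$ of $F$ inside $E$. Since $f_i\in F^*$,
the projection formula gives
$$[F':F]\,N'\alpha=\sum_i\cores_{F'/F}(\psi_i)\cup(f_i)
\quad\text{in }\Br(F).$$ The integer $[F':F]N'$ is prime to
$\ell$. After multiplying by its inverse modulo $\ell^{r+j}$, we
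obtain $\alpha=\sum_i\psi'_i\cup(f_i)$ with $\psi'_i\in
H^1(F,\ZZ/\ell^{r+j})$. Each summand is the class of a cyclic
algebra, split by the cyclic $\ell$-extension of $F$ that
$\psi'_i$ cuts out. The compositum of these extensions is an
abelian $\ell$-extension which splits $\alpha$. This proves
Theorem \ref{main1}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\alpha\in\Br(F)$ have $\ell$-power order, and let $F_\infty$
be the compositum of $F$ with the $\ZZ_\ell$-extension of $\FF_p$.
By Theorem \ref{main1}, $\alpha$ is split by the maximal abelian
pro-$\ell$ extension of $F_\infty$. This field is Galois over $F$,
with a metabelian pro-$\ell$ group, and some finite Galois
subextension already splits $\alpha$. This proves (1). For (2),
apply (1) to each primary component of the class and take the
compositum, whose group is a direct product of groups of prime
power order. Part (3) follows from (1), because every nontrivial
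finite $\ell$-group has a quotient of order $\ell$.
\end{proof}

\end{section}

\end{document}
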